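\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\npar}{par}
\DeclareMathOperator{\pr}{pr}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cZ{\mathcal Z}
\def\g{\mathfrak g}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
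\def\de{\delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\Om{\Omega}
\def\ra{\rightarrow}
\def\op{\oplus}
\def\an#1{\langle #1\rangle}

\begin{document}
\title{Indecomposable representations of quivers:\\
irreducibility and lifting to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a finite quiver, $\al$ a positive root and $k$ an
algebraically closed field. By Kac's theorem, the indecomposable
representations of dimension $\al$ include exactly one family with
$1-\an{\al,\al}$ parameters, and all other families have fewer. We
show that the other families lie in the closure of the first, so that
{\it the set of indecomposable representations is irreducible}. This
is proved for all roots in characteristic zero. In every positive
characteristic it is proved for all roots except proper multiples of
isotropic roots, where we obtain only a partial result.

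The main step is a {\it lifting theorem}. For the same roots, every
indecomposable representation over $\bar\F_p$ is the reduction of an
indecomposable representation over $\bar\Q_p$. To prove it we
construct an equivariant measure on the $p$-adic representation space,
by summing over all lattices and reducing volumes modulo $q-1$.
\end{abstract}

\section{Introduction}
\label{s1}

The representations of a quiver $Q$ with dimension vector $\al$ over
an algebraically closed field $k$ form an affine space $V_\al(k)$, and
the indecomposable ones form a constructible subset $I_\al(k)$. Kac
\cite{Kac1,Kac2,Kac3} proved that $I_\al(k)$ is nonempty exactly when
$\al$ is a positive root, and that it then contains a unique family
with the largest possible number of parameters. We call the closure
$Z_\al(k)$ of this family the {\it main component}.

Kac's theorem leaves open whether $I_\al(k)$ has any other irreducible
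components. If $\al$ is a Schur root it has none, as $I_\al(k)$ is
dense in $V_\al(k)$, and if $\al$ is a real root then $I_\al(k)$ is
one orbit. For the remaining imaginary roots, indecomposability is in
general neither an open nor a closed condition, and it is not clear
that a given indecomposable can be deformed to any other.

Two methods have been used to study $I_\al(k)$ for arbitrary roots.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item {\bf Counting over finite fields}, as in Kac \cite{Kac3} and
Kraft and Riedtmann \cite{KrRi}. This works in all characteristics,
but it does not see which families lie in the closure of which.
\item {\bf Fibres of the moment map}, as in Crawley-Boevey \cite{Craw}
and Crawley-Boevey and Van den Bergh \cite{CBVB}. This detects direct
summands by the traces of idempotents, so it requires the
characteristic to be zero, or large in terms of $\al$. Under that
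restriction, and for indivisible $\al$, irreducibility of $I_\al(k)$
is a direct consequence of \cite{Craw}. This is the closest earlier
work that we know of.
\end{itemize}

Our main result, Theorem \ref{main}, says that {\it $I_\al(k)$ is
irreducible in every characteristic}, with one case excluded: when $k$
has characteristic $p>0$ we assume that $\al$ is not a proper multiple
of an isotropic root. We have not settled the excluded case.
Proposition \ref{rest} shows that there irreducibility can fail only
for finitely many $p$, and only because of finitely many isomorphism
classes.

Section \ref{s2} collects the results we quote. In \S\ref{s3} we treat
characteristic zero, extending Crawley-Boevey's method to divisible
roots. The new ingredient is in \S\ref{s4}, where we lift
indecomposables from a finite field $\F_q$ to a $p$-adic field. When
$\al$ is not a Schur root the lifts we want form a set of measure
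zero. We locate them in the support of a measure with coefficients
modulo a prime dividing $q-1$, defined by an infinite sum over
lattices.

Almost all terms of the sum vanish because $\F_q^\times$ acts freely
on nonsplit extensions. This device is used in Hall algebras by Ringel
\cite{Ring}, Riedtmann \cite{Ried} and Joyce \cite[\S 4.4, \S
4.7]{Joyc}. The construction is also analogous to compact induction of
cuspidal representations \cite{Maut}, and we control the support by
the localization method of Gelfand and Kazhdan, as developed by
Bernstein and Zelevinsky \cite[\S 6]{BeZe}. Finally, \S\ref{s5} shows
that the main component stays irreducible on reduction modulo $p$,
using a lattice argument of Thompson \cite{Thom} and Ribet
\cite{Ribe}, and deduces the main result.

\section{Background material}
\label{s2}

Throughout, $Q=(Q_0,Q_1,s,t)$ is a finite quiver. Loops and oriented
cycles are allowed. The letter $k$ denotes an algebraically closed
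field.

\subsection{Representation spaces}
\label{s21}

\begin{dfn}
Let $0\ne\al\in\N^{Q_0}$. For a commutative ring $R$ set
\begin{equation*}
V_\al(R)=\bigoplus_{a\in Q_1}\Hom(R^{\al_{sa}},R^{\al_{ta}}),\qquad
\g_\al(R)=\prod_{i\in Q_0}\End(R^{\al_i}),
\end{equation*}
and let $G_\al(R)$ be the group of units of $\g_\al(R)$. It acts on
$V_\al(R)$ by $(g\cdot x)_a=g_{ta}x_ag_{sa}^{-1}$. We omit the
subscript $\al$ when it is clear. The {\it Euler form} is
$\an{\al,\be}=\sum_i\al_i\be_i-\sum_a\al_{sa}\be_{ta}$, so that
$\an{\al,\al}=\dim G-\dim V$. Write $\nu(\al)=1-\an{\al,\al}$.

Let $I_\al(k)\subseteq V_\al(k)$ be the set of indecomposable
representations. Its complement is the image of the scheme of pairs
$(x,u)$ with $u\ne0,1$ an idempotent endomorphism of $x$. By
Chevalley's theorem, there is therefore one constructible subset of
the affine space $V_\al$ over $\Z$ whose set of $k$-points is
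$I_\al(k)$ for every $k$. In particular, whether $I_\al(k)$ is
irreducible depends only on the characteristic of $k$.

The function $e(x)=\dim\End(x)$ is upper semicontinuous on the
$\Z$-scheme $V_\al$. By a {\it family} we mean an irreducible,
$G$-stable, constructible subset $X\subseteq V_\al(k)$. Write $e(X)$
for the minimum of $e$ on $X$, which is attained on a dense open
subset. The {\it number of parameters} of $X$ is
\begin{equation}
\npar X=\dim X+e(X)-\dim G.
\label{par}
\end{equation}
It depends only on the closure of $X$.
\end{dfn}

\subsection{Roots and Kac's theorem}
\label{s22}

Write $(\al,\be)=\an{\al,\be}+\an{\be,\al}$, and let $\epsilon_i$ be
the coordinate vectors in $\Z^{Q_0}$. The Weyl group is generated by
the reflections $s_i(\be)=\be-(\be,\epsilon_i)\epsilon_i$ at vertices
$i$ without loops. The {\it real roots} are the Weyl translates of
these $\epsilon_i$. The {\it fundamental region} consists of the
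nonzero $\be\in\N^{Q_0}$ with connected support and
$(\be,\epsilon_i)\le0$ for all $i$. Its Weyl translates are the
positive {\it imaginary roots}.

We always write $\al=n\de$, with $n\ge1$ and $\de$ indivisible. A
positive root $\al$ is {\it isotropic} if $\an{\al,\al}=0$, and {\it
divisible isotropic} if also $n>1$. An isotropic root in the
fundamental region is supported on an extended Dynkin quiver, possibly
a single loop, and is a multiple of the minimal imaginary root of that
quiver.

We use Kac's theorem in the following form; see \cite{Kac2,Kac3,KrRi}.
Part (b) is the geometric form of the fact that the Kac polynomial is
monic of degree $\nu(\al)$.

\begin{thm}
\label{kac}
{\rm(a)} $I_\al(k)$ is nonempty if and only if $\al$ is a positive
root. In that case $\an{\al,\al}\le1$.

\noindent{\rm(b)} Let $\al$ be a positive root. Every family
$X\subseteq I_\al(k)$ has $\npar X\le\nu(\al)$. Equality holds for
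some $X$, and all such $X$ have the same closure $Z_\al(k)$.
\end{thm}

Thus $I_\al(k)$ is irreducible if and only if $I_\al(k)\subseteq
Z_\al(k)$. We also need the resulting bound for families of direct
sums.

\begin{lem}
\label{sums}
Let $X\subseteq V_\al(k)$ be a family whose general member is a direct
sum of indecomposables of dimensions $\be_1,\ldots,\be_r$. Then
$\npar X\le\sum_j\nu(\be_j)$.
\end{lem}

\begin{proof}
We may assume $e$ is constant on $X$. Each $I_{\be_j}(k)$ is a finite
union of families on which $e$ is constant. As $X$ is irreducible, we
can choose one such family $X_j$ for each $j$ so that, with
$D=\{(x_j)\in\prod_jX_j:\bigoplus_jx_j\in X\}$, the map $G\times D\ra
X$ taking $(g,(x_j))$ to $g\cdot\bigoplus_jx_j$ is dominant.

In a nonempty fibre each $x_j$ can move freely in its orbit, and then
$g$ can move in a coset of $\Aut(\bigoplus_jx_j)$. So the fibre has
dimension at least $e(X)+\sum_j(\dim G_{\be_j}-e(X_j))$. By
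\eqref{par} this gives $\npar X\le\sum_j\npar X_j$, and Theorem
\ref{kac}(b) finishes the proof.
\end{proof}

\subsection{Deformed preprojective algebras}
\label{s23}

\begin{dfn}
Identify $V_\al(k)^*$ with $\bigoplus_a\Hom(k^{\al_{ta}},
k^{\al_{sa}})$ by the trace pairing. The {\it moment map}
$\mu:V_\al(k)\times V_\al(k)^*\ra\g_\al(k)$ is
\begin{equation*}
\mu(x,y)_i=\textstyle\sum_{ta=i}x_ay_a-\sum_{sa=i}y_ax_a.
\end{equation*}
For $\la\in k^{Q_0}$, the points of $\mu^{-1}(\la)$ are the modules of
dimension $\al$ over the {\it deformed preprojective algebra}
$\Pi^\la(Q)$. This is the path algebra of the double of $Q$ modulo the
relations $\mu_i=\la_i$.
\end{dfn}

The next theorem is due to Crawley-Boevey and Holland \cite{CBHo}. For
a single loop part (b) is immediate, the algebra being $k[x,y]$.

\begin{thm}
\label{cbh}
Let $k$ have characteristic zero.

\noindent{\rm(a)} Suppose there is no loop at $i$ and $\la_i\ne0$.
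Define $\la'$ by $\la'\cdot\be=\la\cdot s_i(\be)$. Then there is a
$k$-linear Morita equivalence from $\Pi^\la(Q)$ to $\Pi^{\la'}(Q)$
acting as $s_i$ on dimension vectors.

\noindent{\rm(b)} Suppose $Q$ is extended Dynkin with minimal
imaginary root $\de$, that $\la\cdot\de=0$, and that
$\la\cdot\be\ne0$ for all real roots $\be$. Let $e_0$ be the
idempotent of an extending vertex. Then $e_0\Pi^\la(Q)e_0$ is the
coordinate ring of a smooth irreducible affine surface, and $M\mapsto
e_0M$ is a Morita equivalence.
\end{thm}

Our last quoted result is by Baranovsky \cite{Bara}.

\begin{thm}
\label{bar}
In characteristic zero, the variety $\mathcal N_n$ of pairs of
commuting nilpotent $n\times n$ matrices is irreducible of dimension
$n^2-1$.
\end{thm}

\section{Irreducibility in characteristic zero}
\label{s3}

In this section $k$ has characteristic zero and $\al=n\de$ is a
positive root.

\subsection{A dimension count}
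\label{s31}

\begin{dfn}
\label{defP}
Let $P_\al(k)\subseteq V_\al(k)$ be the set of representations all of
whose direct summands have dimension vectors in $\N\de$. It contains
$I_\al(k)$. As $k$ is infinite-dimensional over $\Q$, we can fix
$\la\in k^{Q_0}$ such that
\begin{equation}
\{\be\in\Z^{Q_0}:\la\cdot\be=0\}=\Z\de.
\label{generic}
\end{equation}
Write $W=\mu^{-1}(\la)$, and let $\pr:W\ra V_\al(k)$ be the
projection.
\end{dfn}

The following lemma is from \cite[\S 3]{Craw}. We include the short
proof.

\begin{lem}
\label{fibres}
The image of $\pr$ is $P_\al(k)$. The fibre over $x\in P_\al(k)$ is an
affine space of dimension $e(x)-\an{\al,\al}$.
\end{lem}

\begin{proof}
The linear map $y\mapsto\mu(x,y)$ is the transpose of the map $\g(k)\ra
V(k)$, $u\mapsto(u_{ta}x_a-x_au_{sa})_a$, whose kernel is $\End(x)$.
So its kernel has dimension $e(x)-\an{\al,\al}$, and its image
contains $\la$ if and only if $\sum_i\la_i\tr u_i=0$ for all
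$u\in\End(x)$.

If this holds, then taking $u$ to be the projection to a summand and
using \eqref{generic} gives $x\in P_\al(k)$. Conversely, it holds for
an indecomposable with dimension in $\N\de$, as each endomorphism is a
scalar plus a nilpotent. Taking direct sums of lifts shows that all of
$P_\al(k)$ is in the image.
\end{proof}

\begin{prop}
\label{PinZ}
If $\al$ is not divisible isotropic then $P_\al(k)\subseteq Z_\al(k)$.
\end{prop}

\begin{proof}
Since $\sum_i\tr\mu_i=0=\la\cdot\al$, the variety $W$ is cut out by
$\dim G-1$ equations. Let $W'$ be an irreducible component of $W$. It
is $G$-stable, so $X=\pr(W')$ is a family. By Lemma \ref{fibres},
\begin{equation*}
\dim X+e(X)-\an{\al,\al}\ge\dim W'\ge2\dim V-\dim G+1.
\end{equation*}
As $\dim V=\dim G-\an{\al,\al}$, this says that $\npar X\ge\nu(\al)$.

A general member of $X$ is a sum of indecomposables of dimensions
$n_1\de,\ldots,n_r\de$. Suppose $r\ge2$. Then $n\ge2$, so Theorem
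\ref{kac}(a) and our hypothesis give $\an{\de,\de}=-c$ with $c\ge1$.
Hence
\begin{equation*}
\nu(\al)-\textstyle\sum_j\nu(n_j\de)=c\bigl(n^2-\sum_jn_j^2\bigr)-(r-1)
\ge r(r-1)-(r-1)>0,
\end{equation*}
contradicting Lemma \ref{sums}. So $r=1$. Then $X\cap I_\al(k)$ is
dense in $X$, and Theorem \ref{kac}(b) gives $X\subseteq Z_\al(k)$.
These sets $X$ cover $P_\al(k)$ by Lemma \ref{fibres}.
\end{proof}

\subsection{Multiples of isotropic roots}
\label{s32}

If $\al$ is divisible isotropic then $P_\al(k)$ contains a family with
$n$ parameters, while $\nu(\al)=1$. We therefore work with a closed
subset of $W$.

\begin{thm}
\label{char0}
If $k$ has characteristic zero then $I_\al(k)$ is irreducible for
every positive root $\al$.
\end{thm}

\begin{proof}
By Proposition \ref{PinZ} we may assume $\an{\al,\al}=0$. Choose a
sequence of simple reflections taking $\al$ into the fundamental
region, and transform $\la$ along with it. Condition \eqref{generic}
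is preserved. It shows that $\la_i\ne0$ at each step, because a real
root is not a multiple of an isotropic vector. So Theorem \ref{cbh}(a)
applies at each step. At the end the dimension vector is $n$ times the
minimal imaginary root of an extended Dynkin subquiver, and Theorem
\ref{cbh}(b) applies to this subquiver.

A Morita equivalence is given by tensoring with a finitely generated
projective bimodule, so it applies to flat families of modules. We
obtain an isomorphism from the stack $[W/G]$ to the stack of coherent
sheaves of length $n$ on a smooth irreducible affine surface $S$,
compatible with direct sums. Let $W^{\rm pt}\subseteq W$ correspond to
the sheaves supported at a single point.

Cover $S$ by open sets $U$ with \'etale coordinates $u_1,u_2$. A sheaf
of length $n$ supported at $w\in U$ amounts to an $n$-dimensional
vector space with commuting nilpotent operators $u_1-u_1(w)$ and
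$u_2-u_2(w)$. So there is a morphism from $U\times[\mathcal
N_n/\GL_n]$ onto the part of $[W^{\rm pt}/G]$ lying over $U$, which is
bijective on points and on stabilizers. By Theorem \ref{bar} this part
is irreducible of dimension $2+(n^2-1)-n^2=1$. These parts are open
and any two meet. Hence $W^{\rm pt}$ is irreducible of dimension $\dim
G+1$.

If $x$ is indecomposable then so is any module $(x,y)$, and an
indecomposable sheaf of finite length is supported at one point. Thus
$\pr^{-1}(I_\al(k))\subseteq W^{\rm pt}$. Choose a family $X\subseteq
I_\al(k)$ with $\npar X=\nu(\al)=1$ and $e$ constant. Lemma
\ref{fibres} gives $\dim\pr^{-1}(X)=\dim X+e(X)=\dim G+1$, so
$\pr^{-1}(X)$ is dense in $W^{\rm pt}$. Therefore
$I_\al(k)\subseteq\pr(W^{\rm pt})\subseteq\bar X=Z_\al(k)$.
\end{proof}

\begin{ex}
The method breaks down in small characteristic even for indivisible
roots. Let $Q$ be the oriented cycle with two vertices and
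$\al=(3,2)$. In characteristic $2$ the equation $\la\cdot\al=0$ forces
$\la_1=0$. So $\pr(W)$ contains direct sums of indecomposables of
dimensions $(1,0)$ and $(2,2)$, whichever $\la$ we choose.
\end{ex}

\section{Lifting indecomposables to $p$-adic fields}
\label{s4}

In \S\ref{s41} we construct an equivariant measure on the $p$-adic
representation space, which gives mass $1$ to the set of lifts of any
indecomposable. In \S\ref{s42} we show that such a measure vanishes on
any open set of representations having suitable direct summands.
Section \ref{s43} combines the two.

\begin{ass}
\label{local}
Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$,
uniformizer $\pi$, normalized valuation $\val$ and residue field
$\F_q$. Suppose $q>2$, and fix a prime $\ell$ dividing $q-1$. Fix any
nonzero $\al=n\de\in\N^{Q_0}$.
\end{ass}

\subsection{A measure defined by lattices}
\label{s41}

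\begin{dfn}
The group $\Z^{Q_0}/\Z\de$ is free abelian, so its group algebra over
$\F_\ell$ is a domain. Let $\La$ be its field of fractions, and write
$z^\be\in\La$ for the element given by $\be\in\Z^{Q_0}$. Then
$z^\al=1$, and $z^\be\notin\F_\ell$ if $\be\notin\Z\de$. Define a
character $\chi:G(K)\ra\La^\times$ by
\begin{equation*}
\chi(g)=z^{v(g)},\qquad v(g)=(\val\det g_i)_{i\in Q_0}.
\end{equation*}
It is trivial on compact subgroups and on the scalars $K^\times$.

Let $\vol$ be the Haar measure on $V(K)$ with $\vol V(\cO)=1$. The
volume of a compact open set lies in $\Z[1/q]$, and from now on we
replace it by its image in $\F_\ell\subseteq\La$. An element of $G(K)$
multiplies Haar measure by a power of $q$, and $q=1$ in $\F_\ell$. So
$\vol$ is now {\it $G(K)$-invariant}.
\end{dfn}

\begin{dfn}
A {\it lattice} is a collection $L=(L_i)$ of $\cO$-lattices
$L_i\subset K^{\al_i}$. We identify $L$ with $cL=(cL_i)$ for $c\in
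K^\times$. Each lattice is $gL^0$ for some $g\in G(K)$, where
$L^0=(\cO^{\al_i})$, and we may set $\chi(L)=\chi(g)$. Define
\begin{align*}
C_L=\bigl\{x\in V(K):\;&x_aL_{sa}\subseteq L_{ta}\text{ for all $a$, and}\\
&\text{the representation $L/\pi L$ is indecomposable over $\F_q$}\bigr\}.
\end{align*}
This set is compact and open, and $C_{gL}=g\cdot C_L$.

Let $J$ index the standard basis of $\bigoplus_iK^{\al_i}$. By the
theory of elementary divisors, $L=h\tau L^0$ with $h\in G(\cO)$ and
$\tau$ diagonal with entries $\pi^{\ga_j}$, $j\in J$. Arrange all the
integers $\ga_j$ in increasing order, and let $\gap L$ be the largest
difference between neighbouring terms, or $0$ if $|J|=1$. Then $\gap
L=0$ only for $L=L^0$. For each $N$ only finitely many lattices have
$\gap L<N$, since after scaling they lie between $\pi^{N|J|}L^0$ and
$L^0$.
\end{dfn}

The construction depends on the following cancellation.

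\begin{lem}
\label{cusp}
Let $N\ge1$, and let $B=b+\pi^NV(\cO)$ with $b\in\pi^{1-N}V(\cO)$. If
$\gap L\ge N$ then $\vol(B\cap C_L)=0$.
\end{lem}

\begin{proof}
As $G(\cO)$ permutes the sets $B$ of this form, we may assume $L=\tau
L^0$. By invariance of $\vol$ it is enough to show that
\begin{equation*}
\Sigma=\{y\in C_{L^0}:\tau\cdot y\in B\}
\end{equation*}
has volume $0$. Split $J$ into nonempty subsets $J^+,J^-$ with
$\ga_j-\ga_{j'}\ge N$ for all $j\in J^+$ and $j'\in J^-$. Write $y\in
V(\cO)$ as $y^++y^0+y^-$. Here $y^+$ consists of the matrix entries
with row in $J^+$ and column in $J^-$, and $y^-$ of those with row in
$J^-$ and column in $J^+$.

The element $\tau$ multiplies an entry in row $j$ and column $j'$ by
$\pi^{\ga_j-\ga_{j'}}$. This has two consequences for $y\in V(\cO)$.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] We have $\tau\cdot y^+\in\pi^NV(\cO)$, so the condition
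$\tau\cdot y\in B$ does not involve $y^+$.
\item[(ii)] If $\tau\cdot y\in B$ then $\tau\cdot
y\in\pi^{1-N}V(\cO)$, so $y^-\equiv0$ modulo $\pi$.
\end{itemize}
Let $y\in\Sigma$. By (ii) its reduction is $\bar y^0+\bar y^+$. This
is indecomposable while $\bar y^0$ is block diagonal, so $\bar
y^+\ne0$. For $c\in\F_q^\times$ the representation $\bar y^0+c\bar
y^+$ is isomorphic to $\bar y^0+\bar y^+$, by scaling the basis
vectors in $J^+$. Together with (i), this shows that the $(q-1)$-th
roots of unity in $\cO$ act on $\Sigma$ by scaling $y^+$.

Choose $M\ge1$ so that $\Sigma$ is a union of cosets of $\pi^MV(\cO)$.
The action on these cosets is free, as $\bar y^+\ne0$. So their number
is divisible by $q-1$.
\end{proof}

\begin{prop}
\label{measure}
For compact open $B\subset V(K)$, the sum
\begin{equation}
m(B)=\sum_{\text{\rm lattices }L}\chi(L)\vol(B\cap C_L)\in\La
\label{defm}
\end{equation}
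has finitely many nonzero terms. The function $m$ is finitely
additive, and $m(g\cdot B)=\chi(g)m(B)$ for $g\in G(K)$. If $b\in
V(\cO)$ has indecomposable reduction then $m(b+\pi V(\cO))=1$.
\end{prop}

\begin{proof}
For large $N$, the set $B$ is a finite disjoint union of cosets as in
Lemma \ref{cusp}. So only the finitely many $L$ with $\gap L<N$
contribute to \eqref{defm}. Additivity is clear. Equivariance follows
on replacing $L$ by $gL$, as $\vol$ is invariant. For $B=b+\pi
V(\cO)$, Lemma \ref{cusp} with $N=1$ leaves only the term $L=L^0$. If
$\bar b$ is indecomposable then $B\subseteq C_{L^0}$, and this term is
$q^{-\dim V}=1$.
\end{proof}

\subsection{Vanishing of equivariant measures}
\label{s42}

We follow the method of \cite[\S 6]{BeZe}, and give the details
because $\La$ has positive characteristic.

\begin{dfn}
Let $X\subseteq V(K)$ be $G(K)$-stable and locally closed in the
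$p$-adic topology. Write $\cS(X)$ for the space of locally constant,
compactly supported functions $X\ra\La$, with the action
$(gf)(x)=f(g^{-1}\cdot x)$. Let $A(X)$ be the quotient of $\cS(X)$ by
the span of all $gf-\chi(g)f$.

If $Y\subseteq X$ is closed and $G(K)$-stable then
$0\ra\cS(X\setminus Y)\ra\cS(X)\ra\cS(Y)\ra0$ is exact. This gives an
exact sequence
\begin{equation}
A(X\setminus Y)\longrightarrow A(X)\longrightarrow A(Y)\longrightarrow0.
\label{exact}
\end{equation}

Call $x\in V(K)$ {\it unbalanced} if it has a direct summand over $K$
whose dimension vector is not in $\N\de$.
\end{dfn}

\begin{prop}
\label{vanish}
Let $U\subseteq V(K)$ be open and $G(K)$-stable, and suppose all its
points are unbalanced. Then $A(U)=0$.
\end{prop}

\begin{proof}
By Rosenlicht's theorem \cite{Rose}, a $K$-variety with a $G$-action
has a dense $G$-stable open subset admitting a geometric quotient. So
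by Noetherian induction, $V$ has a finite filtration by closed
$G$-stable $K$-subvarieties such that each successive difference $S$
has a geometric quotient $\rho:S\ra T$. Representations over $K$ which
are isomorphic over $\bar K$ are isomorphic over $K$, by the
Noether--Deuring theorem. Hence each nonempty fibre of $\rho:S(K)\ra
T(K)$ is one $G(K)$-orbit. By \eqref{exact} it suffices to show that
$A(X)=0$ for $X=S(K)\cap U$.

First let $\Om=G(K)\cdot x$ be an orbit in $X$. It is closed in $X$,
hence locally compact, so the orbit map $G(K)\ra\Om$ is open by
Baire's theorem. For a compact open pro-$p$ subgroup $H\subset G(K)$,
let $[H]\in A(\Om)$ be the class of the characteristic function of
$H\cdot x$. Each element of $\cS(\Om)$ is invariant under some such
subgroup $H$, and $Hg\cdot x=g\cdot(g^{-1}Hg)\cdot x$. So the classes
$[H]$ span $A(\Om)$.

If $H'\subseteq H$ is open and normal, the finite $p$-group $H/H'$
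permutes the $H'$-orbits in $H\cdot x$ transitively. As $\chi$ is
trivial on $H$, we get $[H]=p^j[H']$ for some $j$. Passing to
intersections and normal cores, we see that any two of the classes
$[H]$ differ by a factor $p^j\in\F_\ell^\times$, with $j\in\Z$.

Now write $x=x'\op x''$, where $x'$ has dimension $\be\notin\N\de$.
Let $h\in\Aut(x)$ act as $\pi$ on $x'$ and as $1$ on $x''$. Then
$hH\cdot x=hHh^{-1}\cdot x$, so
\begin{equation*}
z^\be[H]=\chi(h)[H]=[hHh^{-1}]=p^j[H]
\end{equation*}
for some $j\in\Z$. Since $z^\be\notin\F_\ell$, this forces $[H]=0$.
Thus $A(\Om)=0$.

Next let $f\in\cS(X)$ and $w\in\rho(X)$. By what we have just proved,
there are finitely many $g_j\in G(K)$ and $f_j\in\cS(X)$ such that
\begin{equation*}
f'=f-\textstyle\sum_j\bigl(g_jf_j-\chi(g_j)f_j\bigr)
\end{equation*}
vanishes on the orbit $\rho^{-1}(w)$. The image under $\rho$ of the
support of $f'$ is compact and misses $w$, so it misses a compact open
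neighbourhood $D_w$ of $w$ in $T(K)$. If $D\subseteq D_w$ is compact
and open, the characteristic function of $\rho^{-1}(D)$ is locally
constant and $G(K)$-invariant. Multiplying the last equation by it
shows that $f\cdot1_{\rho^{-1}(D)}$ is zero in $A(X)$. The image of
the support of $f$ is covered by finitely many disjoint sets $D$ of
this kind. Hence $f$ is zero in $A(X)$.
\end{proof}

\subsection{The lifting theorem}
\label{s43}

\begin{thm}
\label{lift}
Under Assumption \ref{local}, let $\bar x\in V_\al(\F_q)$ be
indecomposable. Then $\bar x$ is the reduction of some $x\in
V_\al(\cO)$ such that every direct summand of $x$ over $\bar K$ has
dimension vector in $\N\de$. In particular, if $\al$ is indivisible
then $x$ is absolutely indecomposable.
\end{thm}

\begin{proof}
Let $B\subset V(\cO)$ be the set of all lifts of $\bar x$, and put
$U=G(K)\cdot B$. By Proposition \ref{measure}, integration against $m$
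is a linear map $A(U)\ra\La$ taking the class of $1_B$ to $1$. So
$A(U)\ne0$. By Proposition \ref{vanish} some point of $U$ is not
unbalanced, and hence neither is some $x\in B$.

The indecomposable summands of $x$ over $K$ then have dimensions in
$\N\de$. Over $\bar K$ each of them splits into indecomposables which
are Galois conjugate, and so have equal dimension vectors. These
vectors lie in $\Q\de\cap\N^{Q_0}=\N\de$.
\end{proof}

\begin{rem}
We may take $K$ unramified. So for indivisible $\al$ and $q>2$, every
indecomposable over $\F_q$ has an absolutely indecomposable lift over
the Witt vectors of $\F_q$. No bound on $p$ in terms of $\al$ is
needed.
\end{rem}

\section{Irreducibility in positive characteristic}
\label{s5}

\subsection{Reduction of the main component modulo $p$}
\label{s51}

We first recall the lattice argument of Thompson \cite{Thom} and Ribet
\cite[\S 2]{Ribe}, in the form we need.

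\begin{lem}
\label{ribet}
Let $K$ be a finite extension of $\Q_p$, with integers $\cO$ and
uniformizer $\pi$. Suppose $x\in V(\cO)$ is indecomposable over $K$
and reduces to $M_1\op M_2$, with $M_1,M_2\ne0$. Then for some $g\in
G(K)$, the point $g\cdot x$ lies in $V(\cO)$ and reduces to a nonsplit
extension of one of $M_1,M_2$ by the other.
\end{lem}

\begin{proof}
After acting by $G(\cO)$ we may write
\begin{equation*}
x_a=\begin{pmatrix}A_a&\pi^rB_a\\ \pi^rC_a&D_a\end{pmatrix}
\end{equation*}
with $r\ge1$ and integral blocks, where $A$ and $D$ reduce to $M_1$
and $M_2$. The reductions of $B$ and $C$ define classes in
$\Ext^1(M_2,M_1)$ and $\Ext^1(M_1,M_2)$. If the first is nonzero, take
$g=\mathop{\rm diag}(1,\pi^r)$. If the second is nonzero, take
$g=\mathop{\rm diag}(\pi^r,1)$.

If both vanish, there is a block off-diagonal $u\in\g(\cO)$ with
\begin{equation*}
u_{ta}x_a-x_au_{sa}\equiv-\begin{pmatrix}0&B_a\\ C_a&0\end{pmatrix}
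\pmod\pi.
\end{equation*}
Then $(1+\pi^ru)\cdot x$ has the same form as $x$, with $r+1$ in place
of $r$. This cannot go on indefinitely. Otherwise the product of the
elements $1+\pi^ru$ would converge to an element of $G(\cO)$ making
$x$ block diagonal.
\end{proof}

\begin{dfn}
Let $\al$ be a positive root. By Theorem \ref{char0}, $Z_\al(\bar\Q_p)$
is the closure of $I_\al(\bar\Q_p)$, so it is defined over $\Q$. Let
$\cZ$ be its closure in the affine space $V_\al$ over $\Z_p$, with the
reduced structure. Then $\cZ$ is integral, flat over $\Z_p$ and
$G$-stable. Its special fibre contains $0$, as $I_\al$ is stable under
multiplication by nonzero scalars. A point of $V(\bar\Z_p)$ lying in
$Z_\al(\bar\Q_p)$ reduces to a point of $\cZ(\bar\F_p)$.
\end{dfn}

We use two standard properties of integral schemes that are flat and
of finite type over $\Z_p$.
\begin{itemize}
\setlength{\itemsep}{0pt}
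\item[(A)] Every irreducible component of the special fibre has the
same dimension as the generic fibre.
\item[(B)] Given a nonempty open subset $Z^\circ$ of the generic
fibre, every $\bar\F_p$-point is the reduction of a $\bar\Z_p$-point
whose generic point lies in $Z^\circ$.
\end{itemize}
We apply (B) with $Z^\circ$ contained in the dense constructible set
$I_\al$. Thus {\it every point of $\cZ(\bar\F_p)$ has a lift which is
indecomposable over $\bar\Q_p$}.

\begin{prop}
\label{special}
For every positive root $\al$ and every prime $p$ we have
$\cZ(\bar\F_p)=Z_\al(\bar\F_p)$.
\end{prop}

\begin{proof}
Let $D$ be an irreducible component of $\cZ(\bar\F_p)$. It is
$G$-stable, as $G$ is connected. By (A) we have $\dim D=\dim
Z_\al(\bar\Q_p)$, and by semicontinuity $e(D)\ge e(Z_\al(\bar\Q_p))$.
So $\npar D\ge\nu(\al)$. By Theorem \ref{kac}(b), it remains to show
that a general point of $D$ is indecomposable.

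Let $y\in D$ lie on no other component and satisfy $e(y)=e(D)$. Such
$y$ form a dense open subset of $D$. Suppose $y\cong M_1\op M_2$ with
$M_1,M_2\ne0$. By (B), $y$ has an absolutely indecomposable lift $x$.
Choose a finite extension $K$ of $\Q_p$ over which $x$ is defined, and
over whose residue field the decomposition of $y$ is defined. Lemma
\ref{ribet} gives an integral point $g\cdot x$ of $Z_\al(\bar\Q_p)$.
After renumbering, its reduction $y'\in\cZ(\bar\F_p)$ fits into a
nonsplit exact sequence
\begin{equation*}
0\longrightarrow M_1\longrightarrow y'\longrightarrow M_2\longrightarrow0.
\end{equation*}

Scaling the extension class to zero shows that $y$ lies in the orbit
closure of $y'$. So any component of $\cZ(\bar\F_p)$ containing $y'$
contains $y$, and therefore $y'\in D$. On the other hand,
\begin{equation*}
e(y')\le\sum_{i=1}^2\dim\Hom(M_i,y')<\sum_{i,j=1}^2\dim\Hom(M_i,M_j)=e(y),
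\end{equation*}
where the second inequality is strict because the identity of $M_2$
does not lift to $y'$. This contradicts $e(y)=e(D)$.
\end{proof}

\subsection{The main theorem}
\label{s52}

\begin{thm}
\label{main}
Let $Q$ be a finite quiver, $\al$ a positive root and $k$ an
algebraically closed field. If $k$ has positive characteristic,
suppose $\al$ is not divisible isotropic. Then the set $I_\al(k)$ of
indecomposable representations of dimension $\al$ is irreducible.
\end{thm}

\begin{proof}
By Theorem \ref{char0} and \S\ref{s21} we may take $k=\bar\F_p$. Let
$\bar x\in I_\al(k)$. It is defined over a finite field $\F_q$ with
$q>2$, and is indecomposable over $\F_q$. By Theorem \ref{lift} it has
a lift $x\in P_\al(\bar\Q_p)$. Proposition \ref{PinZ} gives $x\in
Z_\al(\bar\Q_p)$, so $\bar x\in\cZ(\bar\F_p)$. By Proposition
\ref{special}, $\bar x\in Z_\al(k)$. Hence $I_\al(k)$ is a dense subset
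of the irreducible set $Z_\al(k)$.
\end{proof}

Applying (B) to the point $\bar x\in\cZ(\bar\F_p)$ in this proof
extends the last part of Theorem \ref{lift} to divisible roots, at the
cost of enlarging $K$.

\begin{cor}
If $\al$ is not divisible isotropic, then every indecomposable
representation of dimension $\al$ over $\bar\F_p$ is the reduction of
a representation over $\bar\Z_p$ which is indecomposable over
$\bar\Q_p$.
\end{cor}

Theorem \ref{main} also shows that a closed condition which holds for
a general point of $Z_\al(k)$ holds for all indecomposables. Two such
conditions give:

\begin{cor}
In the situation of Theorem \ref{main}, let $M$ be any indecomposable
of dimension $\al$. If a general point of $Z_\al(k)$ has a
subrepresentation of dimension $\be$, then so does $M$. For any
representation $N$, the dimensions of $\Hom(N,M)$ and $\Hom(M,N)$ are
at least their general values on $Z_\al(k)$.
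\end{cor}

\subsection{The remaining case}
\label{s53}

For divisible isotropic $\al$, the lift given by Theorem \ref{lift}
may be a direct sum of $n$ indecomposables of dimension $\de$, and
need not lie in the main component. Here we can prove only the
following.

\begin{prop}
\label{rest}
Let $\al$ be divisible isotropic. Then $I_\al(k)\setminus Z_\al(k)$ is
a finite union of orbits for every $k$. It is empty unless the
characteristic of $k$ lies in a finite set of primes depending on $Q$
and $\al$.
\end{prop}

\begin{proof}
As $\nu(\al)=1$, Theorem \ref{kac}(b) shows that each family in
$I_\al(k)\setminus Z_\al(k)$ has no parameters. This set is a finite
union of families with $e$ constant, and each of these is then a
single orbit.

Let $\cZ_\Z$ be the closure of $Z_\al(\bar\Q)$ in $V_\al$ over $\Z$.
The indecomposable points outside $\cZ_\Z$ form a constructible set,
whose generic fibre is empty by Theorem \ref{char0}. So it lies over
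finitely many primes. For any other $p$ we have
$I_\al(\bar\F_p)\subseteq\cZ(\bar\F_p)$, and Proposition \ref{special}
applies.
\end{proof}

By Proposition \ref{special} and (B), the orbits in
$I_\al(\bar\F_p)\setminus Z_\al(\bar\F_p)$ are exactly the
indecomposables with no indecomposable lift to $\bar\Q_p$. We know of
no example of such an orbit.

\end{document}
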